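\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\KL}{KL}

\title{Truly sublinear property testing for context-free\\ languages and one-pass logarithmic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much of a word must be read, or stored, in order to estimate its Hamming distance to a formal language. Regular languages have property testers with a constant number of queries, and randomized sliding window testers with constant space. For context-free languages, the existence of sublinear testers has been posed as an open problem in both models.

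We show that a polynomial saving is always possible. For every context-free language $L$ and every $\eps>0$ there is a $c>0$ such that the distance from a word of length $n$ to $L$ can be estimated within $\eps n$ using $\O(n^{1-c})$ nonadaptive queries, and over a sliding window using $\O(n^{1-c})$ bits. The result rests on a general theorem: the same bounds hold for every language that is accepted nondeterministically in one pass and logarithmic space, and the query bound holds for every ordered read-once branching program of polynomial width.
\end{abstract}

\section{Introduction}

Context-free grammars describe nested data such as source code and structured documents. When the data is very long, one may only want to know whether it conforms to the grammar or is far from doing so. A \emph{property tester} decides this by querying few symbols. A \emph{sliding window tester} receives a stream and must decide it at every moment for the last $n$ symbols, using little memory.

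Sliding window testers were introduced by Ganardi, Hucke, Lohrey and Starikovskaya~\cite{GHLS}. They proved that every regular language has a deterministic tester with logarithmic space and a randomized tester with constant space. They asked whether these bounds, or at least the bound $o(n)$, extend to all context-free languages.

The corresponding question about queries is older. Alon, Krivelevich, Newman and Szegedy~\cite{AKNS} showed that regular languages are testable with a constant number of queries, while some context-free language needs $\Omega(\sqrt n)$. Jackman, Palit and Raskhodnikova~\cite{JPR} recently asked for the worst case over all context-free languages, and left open that it might be linear.

\subsection{Our results}

\noindent\textbf{Context-free languages.}
For every context-free language and every constant $\eps>0$, the Hamming distance to the language can be estimated within $\eps n$ with $\O(n^{1-c})$ nonadaptive queries (Theorem~\ref{thm:cfl}), and over a sliding window in space $\O(n^{1-c})$ (Theorem~\ref{thm:sw}). This answers the $o(n)$ question of~\cite{GHLS} for randomized testers with gap $\eps n$, and excludes the linear case in~\cite{JPR}. The constant $c>0$ depends on the language and on $\eps$. It is very small, and we do not determine the optimal exponent.

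\smallskip\noindent\textbf{One-pass logarithmic space.}
The main ingredient does not involve grammars. Every nondeterministic ordered read-once branching program of polynomial width has a distance estimator with $\O(n^{1-c})$ nonadaptive queries (Theorem~\ref{thm:bp}). Hence a deterministic or nondeterministic streaming algorithm with $\O(\log n)$ bits of memory always yields a truly sublinear property tester.

\smallskip\noindent\textbf{Lower bounds.}
For completeness we record that the other bounds proposed in~\cite{GHLS} fail for standard reasons. Palindromes need linear space deterministically and logarithmic space with randomization (Proposition~\ref{prop:lb}).

\smallskip
Theorem~\ref{thm:bp} amounts to estimating the heaviest path in a layered graph from few layers. Plain sampling fails, because some path will fit the sample by accident. We use the following observation. Fix a path and a layer, and consider the states of that layer which can be visited by rerouting the path within radius $\rho$. This set grows with $\rho$ and has polynomial size. So at a typical scale it grows slowly, and the path can be rerouted through states that have short descriptions.

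We use this in three steps. First, a learning argument beats the trivial estimate by $n^{-\gamma}$, for any fixed $\gamma>0$. Second, accumulating this advantage over many scales gives an accurate estimate that saves any fixed power of $\log n$. Third, in a suitable priced version of the problem, savings at different scales multiply, up to an overhead that is an absolute power of the logarithm. The second step beats this overhead at one constant length, and a polynomial saving follows.

\subsection{Related work}

Newman~\cite{New} proved that ordered read-once branching programs of constant width are testable with a constant number of queries. This fails for read-twice programs~\cite{FNS}. Lachish, Newman and Shapira~\cite{LNS} studied the relation between space complexity and testability. Sublinear testers are known for particular context-free languages, notably the Dyck languages~\cite{PRR,FMS,JPR,Str}. Visibly pushdown languages have streaming testers with polylogarithmic space under edit distance~\cite{FMRS}.

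The closest techniques come from edit distance. Sampling on a tree of intervals appears in~\cite{AKO}. Mao and Rubinstein~\cite{MR} exploit that an alignment is nearly straight at most scales. The approximation scheme in~\cite{OAI} combines this with entropy-regularized prediction from earlier estimates for the children of an interval, and our Lemma~\ref{lem:weak} has the same recursive pattern. A general branching program has no geometry of alignments, and the growth argument above takes its place. We also use the standard analysis of exponential weights~\cite{CL}, random ranks in the style of min-hashing~\cite{Bro,Coh}, and the principle of multilevel Monte Carlo~\cite{Gil} that expensive corrections should be sampled rarely.

\section{Testers and branching programs}

For $w\in\Sigma^n$, let $\dist(w,L)$ be the least Hamming distance from $w$ to a word in $L\cap\Sigma^n$. As in~\cite{GHLS}, algorithms are non-uniform in $n$ and their computation is unrestricted. We may therefore assume that $L\cap\Sigma^n\ne\emptyset$. We write $\log$ for the binary logarithm.

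\begin{defn}
An \emph{$\eps$-estimator} for $L$ has query access to $w\in\Sigma^n$ and outputs, with probability at least $2/3$, a number within $\eps n$ of $\dist(w,L)$. A \emph{sliding window $\eps$-estimator} is a randomized streaming algorithm that meets this guarantee for every stream and every time instant, where $w$ consists of the last $n$ symbols. The window is initially filled with a fixed symbol. The space of the algorithm is the number of bits it keeps between steps.
\end{defn}

A \emph{tester with Hamming gap $\eps n$} accepts if $w\in L$ and rejects if $\dist(w,L)>\eps n$, each with probability at least $2/3$. An $(\eps/2)$-estimator gives such a tester.

A \emph{program} of length $n$ consists of disjoint finite \emph{layers} of states $Q_0,\dots,Q_n$ with $|Q_0|=|Q_n|=1$, and sets of edges $E_x\subseteq Q_{x-1}\times Q_x$, called \emph{columns}. Its \emph{width} is $\max_x|Q_x|$. A \emph{segment} is a walk along edges. A \emph{path} is a segment $\sigma=(\sigma_0,\dots,\sigma_n)$ from $Q_0$ to $Q_n$; we assume that one exists. A \emph{branching program} is a program whose edges carry nonempty sets of letters. It accepts the words that can be read along a path. A nondeterministic machine with one-way input and $\O(\log n)$ work space gives branching programs of width $n^{\O(1)}$.

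\section{Main results}

\begin{thm}[branching programs]\label{thm:bp}
For all $r\ge1$ and $\eps>0$ there is a $c>0$ such that the language of every branching program of length $n$ and width at most $n^r$, over any alphabet, has an $\eps$-estimator with $\O(n^{1-c})$ nonadaptive queries.
\end{thm}

\begin{thm}[context-free languages]\label{thm:cfl}
For every context-free language $L$ and every $\eps>0$ there is a $c>0$ such that $L$ has an $\eps$-estimator with $\O(n^{1-c})$ nonadaptive queries.
\end{thm}

\begin{thm}[sliding windows, upper bound]\label{thm:sw}
Let $L$ be context-free, or accepted nondeterministically in one pass and logarithmic space. For every $\eps>0$ there is a $c>0$ such that $L$ has a sliding window $\eps$-estimator, and a sliding window tester with Hamming gap $\eps n$, in space $\O(n^{1-c})$.
\end{thm}

\begin{prop}[sliding windows, lower bounds]\label{prop:lb}
For even $n$, a sliding window tester for binary palindromes with Hamming gap $n/10$ needs space $\Omega(\log n)$. If it is deterministic, it needs space $\Omega(n)$.
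\end{prop}

Section~\ref{sec:back} provides the tools for Theorem~\ref{thm:bp}, which is proved in Section~\ref{sec:bp}. Theorems~\ref{thm:cfl} and~\ref{thm:sw} are proved in Section~\ref{sec:cfl}, and Proposition~\ref{prop:lb} in Section~\ref{sec:lb}.

\section{Weighted programs}\label{sec:back}

A \emph{weighting} $g$ assigns real numbers to the edges of a program. The \emph{$g$-sum} of a segment is its total weight. For a path $\sigma$ we write $g(\sigma)$ for its $g$-sum divided by $n$, and we put $\opt(g)=\max_\sigma g(\sigma)$. Our algorithms know the program and a weighting $g$, the \emph{offset}. A second weighting $f$ with values in $[0,1]$ is hidden. A query reveals $f$ on one column.

We replace width by a more flexible measure. A \emph{code} is a map $\len$ from states to $[0,\infty]$ with $\sum_{q\in Q_x}2^{-\len(q)}\le1$ for all $x$. For a path we put
\[
\len(\sigma)=\frac1n\sum_{x=1}^{n-1}\min\{\len(\sigma_x),\log^4 n\}.
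\]

All algorithms are \emph{oblivious}: the distribution of their query set depends only on numerical parameters, and not on the program, the code or the weights. Hence the same queries serve many instances at once. Every guarantee will say that the output lies in an interval determined by the instance. We can therefore \emph{amplify} an algorithm to error probability $\delta$ by taking the median of $\O(\log(1/\delta))$ runs.

\begin{defn}
An \emph{$(n,r,\delta)$-approximator} is an oblivious algorithm that, for every program of length $n$, every code, every offset $g$ and every hidden $f$, outputs with probability at least $2/3$ a number $R\le\opt(g+f)$ such that
\[
R\ge(g+f)(\sigma)-\delta\qquad\text{for all paths $\sigma$ with }\len(\sigma)\le r\log n .
\]
\end{defn}

The output $\opt(g)$ achieves $\delta=1$ without queries. We will prove the following.

\begin{thm}\label{thm:weighted}
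For all $r\ge1$ and $\eps>0$ there are $c>0$ and $(n,r,\eps)$-approximators with $\O(n^{1-c})$ queries.
\end{thm}

If the width is at most $n^r$, the constant code $r\log n$ admits all paths, so $\opt(g+f)$ is estimated within $\eps$. Theorem~\ref{thm:bp} follows by taking $g=0$ and letting $f$ indicate whether an edge of column $x$ carries the $x$-th letter of $w$.

\paragraph{Plain instances.}
An instance is \emph{plain} if it has polynomial width and offset zero.

\begin{lem}\label{lem:plain}
For all $r\ge1$ and $0<\theta<1$ there is an $r'\ge1$ such that the following holds for large $n$. From a program, a code and an offset $g$ one can construct programs $P_1,\dots,P_{n+1}$ of length $n$ and width at most $n^{r'}$, and numbers $g_1,\dots,g_{n+1}$. Every hidden $f$ induces, column by column, weightings $f_i$ of $P_i$ with values in $[0,1]$ such that:
\begin{enumerate}
\item $g_i+\opt(f_i)\le\opt(g+f)$ for all $i$;
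\item if $\len(\sigma)\le r\log n$ and $g(\sigma)\ge\opt(g)-1$, then some $i$ satisfies $g_i\ge g(\sigma)-2/n$ and $\opt(f_i)\ge f(\sigma)-\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a state outside $Q_0\cup Q_n$ \emph{rare} if its code length exceeds $(2r/\theta)\log n$. Delete the rare states. For any two remaining states that were joined by a segment of length at least two, add a private copy of such a segment with maximal $g$-sum, and give it hidden weight zero. The width is now polynomial, and $\opt(g)$ is unchanged. Every new path projects to an old path with the same offset and no smaller hidden weight. A path $\sigma$ as in (2) has at most $\theta n/2$ rare states. It thus yields a new path $\sigma'$ with $g(\sigma')\ge g(\sigma)$ and $f(\sigma')\ge f(\sigma)-\theta$.

Remove the states that lie on no path, and let $d(q)$ be the largest $g$-sum from $Q_0$ to $q$. The \emph{slack} of an edge $(u,v)$ is $d(v)-d(u)-g(u,v)\ge0$. The slacks along a path $\tau$ add up to $n(\opt(g)-g(\tau))$. Let $P_i$ be the product of the program with a counter that adds $\lceil n\cdot\text{slack}\rceil$ at every edge and may not exceed $in$, with the final states merged. Put $g_i=\opt(g)-i/n$. Then (1) holds. If $\sigma'$ has total slack $S\le n$, then $i=\lceil S\rceil+1$ satisfies (2).
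\end{proof}

We \emph{lift} an algorithm for plain instances as follows. Amplify it, run it on all $P_i$ with the same queries to obtain numbers $R_i$, and output the maximum of $\opt(g)$ and all $g_i+R_i$. This multiplies the number of queries by $\O(\log n)$. The term $\opt(g)$ covers the paths with $g(\sigma)<\opt(g)-1$.

\paragraph{Grids.}
Consider a plain instance. Extend it in both directions by singleton layers and edges of weight zero. Let $B\ge4$ and $h\ge1$ satisfy $B^h\le n$, and let $0\le z<B^h$. The \emph{top intervals} are the intervals $[z+iB^h,z+(i+1)B^h]$, $i\in\Z$, that contain an original column. Their total length is at most $3n$. We split them recursively into $B$ equal \emph{children}. An interval of \emph{level} $d$ has length $B^d$, so the intervals of level $0$ are columns. An interval is \emph{central} if neither it nor any of its ancestors is a first or last child. At most $6nh/B$ columns are not central.

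A \emph{node} is a triple $(J,u,v)$, where $J=[a,b]$ is one of these intervals and $u\in Q_a$, $v\in Q_b$ are joined by a segment. Its value $\val(J,u,v)$ is the largest $f$-sum of such a segment, divided by $|J|$. A node of positive level has a \emph{quotient}, which is a program of length $B$. The layers of the quotient consist of the states at the endpoints of the children of $J$ that lie on a segment from $u$ to $v$. Its edges are the nodes of the children between these states. Thus the value of a node is $\opt(\val)$ in its quotient.

We choose $z$ uniformly, and we order every layer $Q_x$ uniformly at random. In a quotient, the $i$-th state of an interior layer gets code length $1+2\log i$. The two end states get length $0$.

\begin{lem}[Rerouting]\label{lem:hub}
Let $\sigma$ be a path in a program of width $W$. With probability at least $0.9$ there are states $q_x\in Q_x$ with the following properties.
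\begin{enumerate}
\item The states $q_x$ at the endpoints of the top intervals lie on a common path.
\item For every central $J=[a,b]$ of positive level, the states $q_x$ at the endpoints of its children form a path $\sigma^J$ in the quotient of $(J,q_a,q_b)$.
\item For every central column $[x-1,x]$ we have $(q_{x-1},q_x)=(\sigma_{x-1},\sigma_x)$.
\item Let $\Lambda_J$ be the sum of the code lengths on $\sigma^J$, divided by $B$. Then $\sum_J|J|\Lambda_J\le80n(\log W+h)$, where $J$ ranges as in (2).
\end{enumerate}
\end{lem}

\begin{proof}
Let $A_\rho(x)\subseteq Q_x$ be the set of states on segments from $\sigma_{x-\rho}$ to $\sigma_{x+\rho}$. It contains $\sigma_x$ and grows with $\rho$. Let $d(x)$ be the largest $d\le h$ with $x\equiv z\pmod{B^d}$. Put $\rho(x)=\lfloor B^{d(x)-2}\rfloor$, and let $q_x$ be the first state of $A_{\rho(x)}(x)$.

If $\rho(x)+\rho(y)\le y-x$, then $q_x$ is joined to $q_y$ through $\sigma$. Both endpoints of a central interval of level $d$ have $d(x)=d$. This gives (1)--(3).

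Put $a_d(x)=\log|A_{\lfloor B^d\rfloor}(x)|$. This is nondecreasing in $d$, lies in $[0,\log W]$, and vanishes unless $0<x<n$. Let $J$ be central of level $d$, and let $x$ be the position of an interior layer of its quotient. This layer is contained in $A_{B^{d+1}}(x)$, and $q_x$ is the first state of $A_{\lfloor B^{d-3}\rfloor}(x)$. In a random order of a set $A'$, the first element of a subset $A$ has expected rank at most $|A'|/|A|$. So, for fixed $z$, the expected code length of $q_x$ is at most $1+2(a_{d+1}(x)-a_{d-3}(x))$.

This length enters the sum in (4) with coefficient $B^{d-1}$, and $d(x)=d-1$ has probability at most $B^{-(d-1)}$. The sum over $d$ telescopes, so the expectation is at most $3nh+8n\log W$. Markov's inequality gives (4).
\end{proof}

\section{Upper bound for branching programs}\label{sec:bp}

\subsection{A small advantage}

\begin{lem}\label{lem:weak}
For all $r\ge1$ and $0<\gamma<1$ and all large $n$, there is an $(n,r,1-n^{-\gamma})$-approximator with at most $\sqrt n$ queries.
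\end{lem}

\begin{proof}
Put $\eta=n^{-\gamma}$ and $K=\ln(1/\eta)$, and take $r'$ from Lemma~\ref{lem:plain} with $\theta=1/4$. We give an algorithm for plain instances of width $n^{r'}$ that makes $n^{1/3+o(1)}$ queries. It outputs $R\le\opt(f)$, and $R\ge2\eta$ if $\opt(f)\ge1/2$. Its lift proves the lemma. Indeed, paths with $f(\sigma)<3/4$ are covered by $\opt(g)$, and for the others the output is at least $g(\sigma)+2\eta-2/n\ge g(\sigma)+\eta$.

\emph{The algorithm.} Let $T$ be an integer constant with $160r'\log n/T\le K/20$. Use a random grid with $h=3T$ and $B=\lfloor n^{1/h}\rfloor$, so that $B^h\ge n/2$. Every interval of positive level samples $N=\lceil\log^4n\rceil$ of its children independently. For each node $e$ and each round $k=1,\dots,T$ we define $y_k(e)\in[-K,0]$. At level $0$ let $y_k(e)=\ln\max\{f(e),\eta\}$.

Now take a node of positive level and work in its quotient. For an edge $e=(q,q')$ put $\pi(e)=2^{-\len(q)-\len(q')}$. For a distribution $\mu$ on paths, with marginal $\mu_i$ on column $i$, let
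\[
\Phi_k(\mu)=\frac1B\sum_{i=1}^B\sum_e\mu_i(e)\Big(\sum_{j\le k}y_j(e)-\ln\frac{\mu_i(e)}{\pi(e)}\Big).
\]
Let $\mu^k$ maximize $\Phi_{k-1}$. Put $t_{k,i}=\ln\sum_e\mu^k_i(e)\exp(y_k(e))$, and let $t_k$ be the mean of $t_{k,i}$ over all $i$. The value $y_k$ of our node is the mean of $t_{k,i}$ over the sample, minus $1$, raised to $-K$ if necessary. The output $R$ is the maximum of $(B^h/n)(\exp(y_k)-\eta)$ over all rounds and all top nodes that lie on a path.

\emph{Queries.} Let $c(d,k)$ columns suffice to compute rounds $1,\dots,k$ for all nodes of an interval of level $d$. The distribution $\mu^k$ uses only earlier rounds. Hence
\[
c(d,k)\le Nc(d-1,k)+Bc(d-1,k-1),\qquad c(d,0)=0,\qquad c(0,k)\le1 .
\]
This gives $c(h,T)\le(N+1)^hB^{T-1}\le n^{1/3+o(1)}$. There are at most six top intervals.

\emph{Soundness.} The numbers $t_{k,i}\in[-K,0]$ depend only on the samples of proper descendants. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ we have $t_k-2\le y_k\le t_k$ for all nodes and rounds. Assume this. Then $\exp(y_k)\le\val+\eta$ for every node, by induction on the level, because
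\[
\exp(t_k)\le\frac1B\sum_i\sum_e\mu^k_i(e)\exp(y_k(e))\le\opt(\val)+\eta .
\]
Hence $R\le\opt(f)$.

\emph{Completeness.} The maximizer $\mu^k$ is positive on every edge, since entropy has infinite slope at zero. First-order optimality then gives, for every $\nu$,
\[
\Phi_{k-1}(\nu)\le\Phi_{k-1}(\mu^k)-\frac1B\sum_i\KL(\nu_i\|\mu^k_i),
\]
where $\KL$ is relative entropy with natural logarithms. By Jensen's inequality, $\sum_e\nu_i(e)y_k(e)-\KL(\nu_i\|\mu^k_i)\le t_{k,i}$. Therefore $\max\Phi_k\le\max\Phi_{k-1}+t_k$. Since $\Phi_0\le0$, we get $\sum_kt_k\ge\max\Phi_T$.

Let $f(\sigma)\ge1/2$, and apply Lemma~\ref{lem:hub}. For $J=[a,b]$ put $Y(J)=K+\frac1T\sum_ky_k(J,q_a,q_b)\ge0$. For central $J$ of positive level, evaluating $\Phi_T$ at the single path $\sigma^J$ gives
\[
|J|\,Y(J)\ge\sum_{J'\text{ child of }J}|J'|\,Y(J')-2|J|-2|J|\Lambda_J/T .
\]
At least $n/3$ edges of $\sigma$ have weight at least $1/4$. For large $n$, at least $n/4$ of them lie in central columns. Summing over the central intervals yields
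\[
\sum_{J\text{ top}}|J|\,Y(J)\ge\frac n4(K-\ln4)-6nh-\frac{160n(r'\log n+h)}T\ge\frac{nK}6 .
\]
So some top node on a path has $y_k\ge-K+K/18$ in some round. Hence $R\ge\frac12\eta(\exp(K/18)-1)\ge2\eta$.
\end{proof}

\subsection{A polylogarithmic saving}

An advantage $\eta$ over the trivial estimate can be accumulated over about $1/\eta$ scales. The estimates from the lower scales serve as offsets.

\begin{lem}[Boosting]\label{lem:boost}
For all $r\ge1$ and $0<\eps<1$ there are $\hat r$ and $C$ such that the following holds for large $n$. Let $0<\eta<1$, and let the integers $B,h$ satisfy $B^h\le n\le B^{2h}$ and $C/\eta\le h\le B/C$. If there is a $(B,\hat r,1-\eta)$-approximator with $q$ queries, then there is an $(n,r,\eps)$-approximator with $\O(nhq\log^2n/B)$ queries.
\end{lem}

\begin{proof}
Let $\theta=\eps/3$, and take $r'$ from Lemma~\ref{lem:plain}. By lifting, it suffices to estimate $\opt(f)$ from below within $\theta$ for plain instances of width $n^{r'}$.

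Use a random grid with parameters $B$ and $h$. We compute an estimate $y$ for every node, with $y=0$ at level $0$. At a higher node, for every $\psi=(1-\eta)^i$ with $0\le i\le h$, run the given approximator on the quotient. Use the offset $y/\psi$ and the hidden weighting $(\val-y)/\psi$ clipped to $[0,1]$, and multiply the result by $\psi$. The estimate of the node is the maximum of these numbers and $\opt(y)$.

A query to a child interval is answered by reading all its columns. Each interval uses fresh randomness, and all its nodes share their queries. Amplification by a factor $\O(\log n)$ makes all runs correct with probability $0.9$, and then $0\le y\le\val$ everywhere. Each level costs $\O(nq\log n/B)$ queries. The output is the maximum of $\frac1n\sum|J|\,y$ over all sequences of top nodes that form a path. It is at most $\opt(f)$.

Apply Lemma~\ref{lem:hub} to an optimal path $\sigma$. Call a central interval $J$ of positive level \emph{cheap} if $\Lambda_J\le\hat r\log B$. Since $r'\log n+h\le3r'h\log B$, the others have total length at most $240r'nh/\hat r$. Call a column \emph{kept} if it is central and at least $h/2$ of its ancestors are cheap. For large $C$ and $\hat r$, all but $6nh/B+480r'n/\hat r\le\theta n/2$ columns are kept.

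Let $\tau(J)$ be the $f$-sum of $\sigma$ over the kept columns of $J$, divided by $|J|$. Write $y(J)$ and $\val(J)$ for the values at $(J,q_a,q_b)$. By induction, $\val(J)\ge\tau(J)$. If $J$ has a kept column, let $i(J)$ be the minimum, over its kept columns, of the number of cheap intervals that contain the column and are contained in $J$. We claim that
\[
y(J)\ge\tau(J)-(1-\eta)^{i(J)} .
\]
This is clear at level $0$. Otherwise let $i$ be the minimum of $i(J')$ over the children $J'$ with kept columns, and let $\psi=(1-\eta)^i$. Every child satisfies $y(J')\ge\tau(J')-\psi$, including those without kept columns. Thus $\opt(y)\ge\tau(J)-\psi$, which suffices if $J$ is not cheap. If $J$ is cheap, note that $\psi$ times the total weight of the edge $J'$ of $\sigma^J$ is $\min\{\val(J'),y(J')+\psi\}\ge\tau(J')$. So the approximator gives $y(J)\ge\tau(J)-(1-\eta)\psi$, which proves the claim.

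For large $C$, the output is therefore at least $\opt(f)-\theta/2-3\exp(-\eta h/2)\ge\opt(f)-\theta$.
\end{proof}

\begin{cor}\label{cor:polylog}
For all $r,D\ge1$ and all large $n$, there is an $(n,r,1/2)$-approximator with at most $n/\log^Dn$ queries.
\end{cor}

\begin{proof}
Let $\ell=\log n$, $b=2D+8$, $h=\lfloor\ell/(b\log\ell)\rfloor$ and $B=\lfloor n^{1/h}\rfloor=\Theta(\ell^b)$. Lemma~\ref{lem:weak} with $\gamma=1/(2b)$ supplies $\eta=\Theta(\ell^{-1/2})$ and $q\le\sqrt B$. Lemma~\ref{lem:boost} then gives $\O(n\ell^{3-b/2})=\O(n/\ell^{D+1})$ queries.
\end{proof}

\subsection{A polynomial saving}

We pass to a problem in which savings compose. Let $n=2^\ell$. A \emph{graded weighting} is a sequence $F=(F_0,\dots,F_\ell)$ of arbitrary hidden weightings. Revealing $F_j$ on one column has \emph{price} $2^j$. Define, edge by edge,
\[
F^+=\max_jF_j,\qquad F^-=\min_j\,(F_j-j).
\]
Reading all of $F_0$ has price $2^\ell$ and certifies the value $\opt(F^-)$. We want to certify $\Omega(\ell)$ more at nearly the same price.

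Fix $\alpha\in(0,1]$. For $E,a\ge0$, let $\mathcal S(\ell,E,a)$ be the following statement. There is an oblivious algorithm of total price at most $2^{\ell+E}$ that, for every program of length $2^\ell$, every code and every graded weighting, outputs with probability at least $2/3$ a number $R$ with
\[
\max_\sigma\big(F^-(\sigma)+\alpha\ell-E-a\len(\sigma)\big)\le R\le\opt(F^+).
\]

\begin{lem}[Splitting]\label{lem:split}
There is an absolute constant $C\ge1$ such that the following holds for all $\ell\ge C$ and $a\le1$. If $\mathcal S(k,E_k,a)$ holds for all integers $k\in[\ell/3,2\ell/3]$, then so does
\[
\mathcal S\Big(\ell,\ \max_k(E_k+E_{\ell-k})+C\log\ell,\ a\Big(1+\frac{C\log\ell}\ell\Big)+\frac C{\ell^3}\Big).
\]
\end{lem}

\begin{proof}
All implicit constants in this proof are absolute. Read $g=F_0$ everywhere, and replace each $F_j$ by $\max\{F_j,g\}$. This preserves $F^+$ and does not decrease $F^-$. Now
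\begin{equation}\label{eq:range}
g-\ell\le F^-\le g .
\end{equation}
Put $\pi(q)=2^{-\len(q)}$, and extend $\pi$ additively to subsets of a layer. For every $k\in[\ell/3,2\ell/3]$ we make $3(\ell+1)$ independent trials, and we output the largest result.

\emph{One trial.} Let $m=2^k$ and $k'=\ell-k$. Choose $0\le z<m$ uniformly. The \emph{cuts} $z+im$, for $1\le i<2^{k'}$, divide the program into $2^{k'}$ blocks. All blocks but the first and the last have length $m$. The \emph{outer program} consists of $Q_0$, $Q_n$ and the layers at the cuts. It has an edge $(u,v)$ whenever a segment joins $u$ to $v$ across one block.

Order each layer by independent exponential clocks with rates $\pi(q)$, placing states of rate zero last. Give the $i$-th state the outer code length $\len'=(1+1/\ell)\log i+\log(\ell+1)$. This is a code, because $\sum_ii^{-1-1/\ell}\le\ell+1$.

For an outer edge $(u,v)$, let $G_*(u,v)$ be the largest $g$-sum from $u$ to $v$, divided by $m$. Call the edge \emph{active} if its block is neither first nor last and $\len'(u),\len'(v)\le k'^4$. We define a graded weighting $(G_0,\dots,G_{k'})$ of the outer program. On inactive edges, $G_j=G_*$.

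For an active edge, an integer $0\le t\le\ell+1$ and a position $x$ in the block, let $D_t(x)\subseteq Q_x$ consist of the states on segments from $u$ to $v$ with $g$-sum at least $m(G_*(u,v)-t)$. Define a code by
\[
\len_t(q)=\len(q)+\log\pi(D_t(x))\qquad\text{for }q\in D_t(x)\text{ with }\pi(q)>0,
\]
and $\len_t(q)=\infty$ otherwise. For each $t$, run the algorithm for $\mathcal S(k,E_k,a)$ on the program between $u$ and $v$, with code $\len_t$ and graded weighting $(F_j,\dots,F_{j+k})$. Let $G_j(u,v)$ be the maximum of the results and $G_*(u,v)$.

The trial runs the algorithm for $\mathcal S(k',E_{k'},a)$ on the outer program, with independent randomness. It evaluates $G_j$ only where it is queried.

\emph{Price and soundness.} There are $2^{\O(\ell^4)}$ inner instances. Amplification by a factor $\O(\ell^4)$ therefore makes all inner and outer results of all trials correct with probability $0.9$. The inner instances for one block and one $j$ share their queries. So an outer query of price $2^j$ is answered at price $\O(\ell^4)\,2^{j+k+E_k}$. The total price is at most $\ell^{\O(1)}2^{\ell+\max_k(E_k+E_{k'})}$. Moreover, $mG_j(u,v)$ is at most the largest $F^+$-sum from $u$ to $v$. Hence every trial returns at most $\opt(F^+)$.

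\emph{A good scale.} Fix a path $\sigma$ that maximizes the claimed lower bound. For $0<x<n$, let $A_\rho(x)\subseteq Q_x$ be the set of states on paths that agree with $\sigma$ at all positions at distance at least $\rho$ from $x$, and whose $g$-sum is at least that of $\sigma$ minus $\rho$. These sets contain $\sigma_x$ and grow with $\rho$. Call $x$ \emph{light} if $\len(\sigma_x)\le\ell^4$. For light $x$, the number $\phi_\rho(x)=-\log\pi(A_\rho(x))$ lies in $[0,\len(\sigma_x)]$ and is nonincreasing in $\rho$.

For a given $k$, put $\rho=\lfloor m/\ell^5\rfloor$. There are $\Omega(\ell/\log\ell)$ choices of $k$ with pairwise disjoint ranges $[\rho,2m]$. By telescoping, one of them satisfies
\begin{equation}\label{eq:scale}
\frac1n\sum_{x\text{ light}}\big(\phi_\rho(x)-\phi_{2m}(x)\big)\le\O\Big(\frac{\log\ell}\ell\Big)\len(\sigma).
\end{equation}
Consider a trial with this $k$. At every cut $x$, reroute $\sigma$ through the first state of $A_\rho(x)$, using a path that witnesses its membership. The changes are disjoint. Let $\sigma'$ be the resulting path, and let $\omega$ be its trace in the outer program. By~\eqref{eq:range}, each cut lowers the $F^-$-sum by at most $\rho+2\rho\ell$. Hence $F^-(\sigma')\ge F^-(\sigma)-1$.

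\emph{Code lengths.} For $0<x<n$, put $b(x)=\len(\sigma_x)-\phi_{2m}(x)$ if $x$ is light and has distance at least $\rho$ from all cuts. Put $b(x)=k^4$ otherwise. Let
\[
X=\len'(\omega)+\frac1n\sum_xb(x)\ \ge0 .
\]
A position is a cut with probability at most $1/m$, and it then enters $\len'(\omega)$ with coefficient $m/n$. A state $q\notin A$ precedes all states of a set $A$ with probability at most $\pi(q)/\pi(A)$. So the first state of $A$ has expected rank at most $1/\pi(A)$.

The values $b(x)$ at distance less than $\rho$ from a cut contribute at most $1$ to $X$. Apart from these, a light position contributes at most
\[
(1+1/\ell)\,\phi_\rho(x)+\log(\ell+1)+\len(\sigma_x)-\phi_{2m}(x)
\]
to $n\,\mathbf E[X]$. Any other position contributes at most $k'^4+k^4\le\ell^4$, by the truncation in the definition of $\len'(\omega)$. By Markov's inequality, $X\le(1+1/\ell)\mathbf E[X]$ has probability at least $1/(\ell+1)$. Together with~\eqref{eq:scale}, this shows that with probability at least $0.9$ some trial has
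\begin{equation}\label{eq:X}
X\le\big(1+\O(\log\ell/\ell)\big)\len(\sigma)+\O(\log\ell).
\end{equation}

\emph{Completeness.} Let $(u,v)$ be an edge of $\omega$. Let $S$ and $S_g$ be the $F^-$-sum and the $g$-sum of $\sigma'$ on its block, both divided by $m$. Then $S\le S_g\le G_*(u,v)$. We claim that an active edge satisfies
\begin{equation}\label{eq:block}
G^-(u,v)\ge S+\alpha k-E_k-\frac am\sum_{x\text{ inside the block}}b(x).
\end{equation}
Let $t=\lceil G_*(u,v)-S_g\rceil$. If $t>\ell+1$, then $G^-\ge G_*-k'\ge S+k$, and we are done.

Otherwise, $\sigma'_x\in D_t(x)\subseteq A_{2m}(x)$ for all $x$ inside the block. To see the inclusion, reroute $\sigma$ only at the two ends of the block, and then insert a segment that witnesses membership in $D_t(x)$. The resulting path agrees with $\sigma$ at distance at least $2m$ from $x$, and it loses at most $2\rho+m\le2m$ in $g$-sum. It follows that $\min\{\len_t(\sigma'_x),k^4\}\le b(x)$. Also $(F_j,\dots,F_{j+k})^-\ge F^-+j$. So the guarantee of the inner algorithm gives~\eqref{eq:block}.

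An inactive edge has $G^-\ge S-k'$, so it misses~\eqref{eq:block} by at most $\ell$. The fraction of inactive edges on $\omega$ is at most $2^{1-k'}+2\len'(\omega)/k'^4$. Averaging over the blocks, the trial returns at least
\begin{align*}
&G^-(\omega)+\alpha k'-E_{k'}-a\len'(\omega)\\
&\qquad\ge F^-(\sigma)+\alpha\ell-E_k-E_{k'}-\big(a+\O(\ell^{-3})\big)X-2 .
\end{align*}
With~\eqref{eq:X} this proves the lemma.
\end{proof}

\begin{prop}\label{prop:adv}
For every $r\ge1$ there is an $\alpha\in(0,1]$ such that, for all large powers of two $n$, there is an $(n,r,1-\alpha/3)$-approximator with at most $n^{1-\alpha/10}$ queries.
\end{prop}

\begin{proof}
Take $C$ from Lemma~\ref{lem:split} and put $D=300C$. Let the integer $\ell_0$ be sufficiently large in terms of $r$ and $C$. Put
\[
j=\lfloor D\log\ell_0\rfloor,\qquad\alpha=\frac j{6\ell_0},\qquad a_*=\frac\alpha{10r},\qquad\beta=\frac{4C\log\ell_0}{\ell_0}\le\frac\alpha{10}.
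\]

We first show $\mathcal S(\ell,1,a_*)$ for $\ell_0\le\ell\le3\ell_0$. Read $F_0$ everywhere. Run the $(2^\ell,10r,1/2)$-approximator of Corollary~\ref{cor:polylog} with offset $F_0/j$ and hidden weighting $(F_j-F_0)/j$ clipped to $[0,1]$. The price is at most $2^\ell+2^j2^\ell/\ell^D\le2^{\ell+1}$. On every edge, $j$ times the total weight lies between $F^-+j$ and $F^+$. Output the larger of $\opt(F_0)$ and $j$ times the result. If $\len(\sigma)\le10r\ell$, the output is at least $F^-(\sigma)+j/2\ge F^-(\sigma)+\alpha\ell$. Otherwise $a_*\len(\sigma)\ge\alpha\ell$, and $\opt(F_0)\ge F^-(\sigma)$ suffices.

By induction, $\mathcal S(\ell,E_\ell,a_\ell)$ holds for all $\ell\ge\ell_0$, where
\[
E_\ell=\beta\ell-2C\log\ell,\qquad a_\ell=a_*\big(2-\sqrt{\ell_0/\ell}\big).
\]
Indeed, in the base range $E_\ell\ge1$ and $a_\ell\ge a_*$. For $\ell>3\ell_0$ apply Lemma~\ref{lem:split} with $a=a_{2\ell/3}$. Since $\ell_0$ is large and $a_*\ge1/(60r\ell_0)$, we have
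\begin{gather*}
E_k+E_{\ell-k}+C\log\ell\le\beta\ell-4C\log(\ell/3)+C\log\ell\le E_\ell,\\
a_\ell-a_{2\ell/3}\ge\tfrac15a_*\sqrt{\ell_0/\ell}\ge2a_*C\log\ell/\ell+C/\ell^3 .
\end{gather*}
In particular, $\mathcal S(\ell,\alpha\ell/10,\alpha/(5r))$ holds for all $\ell\ge\ell_0$.

Now let $n=2^\ell$, and let $g$ and $f$ be given. Put $i_0=\lceil\alpha\ell/5\rceil$ and
\[
F_i=\ell g+\min\{i-i_0,\ \ell f\}\qquad(0\le i\le\ell).
\]
For $i\le i_0$, the weighting $F_i$ is known without queries. So the algorithm queries at most $2^{\ell+\alpha\ell/10-i_0}\le n^{1-\alpha/10}$ columns of $f$. We have $F^+\le\ell(g+f)$ and $F^-\ge\ell(g+f)-\ell-i_0$. Hence $R/\ell\le\opt(g+f)$. If $\len(\sigma)\le r\ell$ and $\ell$ is large, then
\[
R/\ell\ge(g+f)(\sigma)-1-i_0/\ell+0.7\alpha\ge(g+f)(\sigma)-(1-\alpha/3).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Take $\hat r$ and $C$ from Lemma~\ref{lem:boost}, and take $\alpha$ from Proposition~\ref{prop:adv} applied to $\hat r$. Let $\eta=\alpha/3$ and $h=\lceil C/\eta\rceil$. Let $B$ be the largest power of two with $B^h\le n$. For large $n$, Lemma~\ref{lem:boost} gives an approximator with $\O(nB^{-\alpha/10}\log^2n)$ queries. So we may take $c=\alpha/(20h)$.
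\end{proof}

\section{Upper bound for context-free languages}\label{sec:cfl}

Context-free languages can require exponential width, so Theorem~\ref{thm:bp} does not apply directly. We first change the parse tree so that it hardly branches within a polynomial range of scales. We then estimate each non-branching part by two nested applications of Theorem~\ref{thm:weighted}.

\paragraph{The grammar.}
Start with a reduced grammar in Chomsky normal form for the nonempty words of $L$. For each recursive nonterminal $A$ fix a derivation $A\Rightarrow^+uAv$ with terminal words $u,v$. Let $p$ be a common multiple of the lengths $|uv|$. Annotate every nonterminal with the residues modulo $p$ of the two boundaries of its yield, and remove unproductive nonterminals. In every sentential form, the annotations of adjacent symbols then agree. By pumping in the original grammar, a recursive nonterminal derives words of all sufficiently large lengths in its residue class.

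A \emph{component} is a strongly connected component of the graph of nonterminals. It is \emph{branching} if it contains all three symbols of some rule $A\to A'A''$. Let $\kappa$ be the number of components.

A \emph{partial tree} is a parse tree that may also have \emph{blank} leaves. A blank is labelled with a nonterminal $A$ and covers an interval whose length is that of some word derived from $A$. The \emph{size} of a tree node is the length of its interval. The \emph{score} of a partial tree is the number of its terminal leaves that agree with $w$. The largest score of a partial tree for all of $w$ is $\agr(w)=n-\dist(w,L)$.

\subsection{Parse trees with few forks}

A tree has \emph{order} at most $K$ if its nodes can be partitioned into downward paths, called \emph{spines}, such that every root-to-leaf path meets at most $K$ spines. When trees are substituted for leaves, orders at most add.

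\begin{lem}\label{lem:glue}
For every $\eps>0$ there are $K_0$ and $C_0$ with the following property. Consider a derivation tree whose inner nodes lie in one branching component. Suppose that its leaves, called \emph{items}, are $k$ nonterminals covering consecutive intervals of total length $Z$, in accordance with their annotations. Then there is a derivation tree of order at most $K_0$, with the same root label and interval, whose leaves are blanks and some of the items in their old positions. The omitted items have total length at most $\eps Z+C_0k$.
\end{lem}

\begin{proof}
Let $A$ be the root label. We use two facts, with constants depending only on the grammar.

(a) Any $g$ consecutive items $X_1,\dots,X_g$ satisfy $A\Rightarrow^*\xi X_1\cdots X_g\xi'$ with $|\xi\xi'|=\O(g)$. Indeed, the paths from the root to these items consist of $g-1$ branching nodes and $\O(g)$ chains. The side children of the chains lie to the left of $X_1$ or to the right of $X_g$. Shorten each chain by cutting between repeated labels.

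(b) Since the component is branching, $A\Rightarrow^*\xi_1A\xi_2A\xi_3$ for fixed strings $\xi_i$. Hence $A\Rightarrow^*(\xi_1A\xi_2)^tA\xi_3^t$ by a tree of bounded order, for every $t$.

Let $G=\lceil4/\eps\rceil$. Let $C_1$ be a large constant, and put $\tau_i=(C_1G)^i$ and $\tau=\tau_{2G+2}$. An item is \emph{big} if its length is at least $\tau$, and \emph{small} otherwise.

Assume first that the tree is \emph{balanced}, meaning that no item is longer than $Z/G^2$. We omit items in three steps.
\begin{enumerate}
\item At each end, omit items until their length reaches $C_1\tau k$ or none are left.
\item Divide the remaining big items into consecutive batches of $G$, and omit the shortest item of each complete batch. The remaining items form stretches, each with at most $2G$ big items and at most $2G+1$ maximal sequences of small items.
\item In each stretch, choose $0\le i\le2G+1$ such that none of these sequences has total length in $(\tau_i,\tau_{i+1}]$. Omit the sequences that are longer than $\tau_i$.
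\end{enumerate}
The omitted length is at most $3Z/G+(2C_1+1)\tau k$. The remaining items form \emph{groups} of consecutive items. A group has $g\le5G\tau_i$ items, where $i$ belongs to its stretch. On each side it has omitted length at least $\tau_{i+1}\ge C_1g/5$.

If no group remains, make the root blank. If there are $t$ groups, derive $2t+1$ copies of $A$ by (b), and expand the even-numbered copies into the groups by (a). Between groups of $g$ and $g'$ items there are now $\O(g+g')$ symbols. At each end there are $\O(k)$ symbols. Every such gap contains a copy of $A$. Make all these symbols blank. Give each its shortest length, except for one $A$ per gap, which takes the remaining length. By the annotations, this length has the right residue. For large $C_1$, it is large enough to be derived from $A$. The tree has bounded order, because the groups have boundedly many items.

If the tree is not balanced, keep the path from the root to an item longer than $Z/G^2$. Treat the subtrees hanging off this path recursively. Each round reduces the total length of the pending subtrees by a factor $1-G^{-2}$. After $G^3$ rounds this length is at most $Z/G$, and we make them blank. The balanced subtrees that occur are disjoint. So the total loss is at most $4Z/G+(2C_1+1)\tau k$, and the order grows by at most $G^3$.
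\end{proof}

A tree node is \emph{$s$-large} if it is not blank and its size exceeds $s$. An \emph{$s$-fork} is a tree node with two $s$-large children.

\begin{lem}\label{lem:forks}
For every $\eps>0$ there are $H$ and $K$ with the following property. Let $M\ge2$ and $s_i=M^{2i}$. For every $w\in\Sigma^n$ there are an $i<H$ and a partial tree with score at least $\agr(w)-\eps n$ that has at most $Kn/s_{i+1}$ many $s_i$-forks.
\end{lem}

\begin{proof}
Let $H=H_1H_2$, for constants chosen below. An optimal parse tree has fewer than $2n$ nonterminal nodes. Hence, for some $a<H_1$, at most $2n/H_1$ of them have size in $(s,S]$, where $s=s_{aH_2}$ and $S=s_{(a+1)H_2}$. Call them \emph{middle} nodes. A \emph{core} is a maximal connected set of middle nodes, together with their children.

Split the middle nodes into maximal connected sets with labels in one component. If the component is not branching, such a set is a path. If it is branching, apply Lemma~\ref{lem:glue} with parameter $\eps/(3\kappa)$, taking as items the children outside the set. Every position lies below at most $\kappa$ sets, and there are at most $4n/H_1$ items in all. So the score drops by at most $\eps n/3+4C_0n/H_1$, which is at most $2\eps n/3$ for large $H_1$. Every core now has order at most $K_1=\kappa\max\{K_0,2\}$. Its leaves are blank or have size at most $s$.

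Each position lies below the top nodes of at most $K_1$ spines of cores. So one of the $H_2$ ranges $(s_i,s_{i+1}]$ inside $(s,S]$ has at most $K_1n/H_2$ positions below spine tops with size in that range. Make those tops blank. For large $H_2$ this costs at most $\eps n/3$.

An $s_i$-fork in a core now has a child that is a spine top of size greater than $s_{i+1}$. There are at most $K_1n/s_{i+1}$ such tops. Any other $s_i$-fork has size greater than $S$. Each of its children has size greater than $S$ or is the root of a core, so both have size greater than $s_{i+1}$. There are at most $n/s_{i+1}$ such nodes. Take $K=K_1+1$.
\end{proof}

\subsection{Estimating runs}

Fix $s$ and $M$, and put $S=sM^2$. Partition $\Z$ into nested intervals: \emph{cells} of length $s$, \emph{blocks} of length $sM$ and \emph{regions} of length $S$. The word $w$ occupies an arbitrary interval of $\Z$.

A \emph{configuration} is a nonterminal together with a nonempty interval $[a,b]$ of positions of $w$. A \emph{move} applies a binary rule, splits the interval, and continues with one child. The other child, the \emph{side child}, must be able to derive a word of its length. If the side child is on the left, we have a \emph{left move} with \emph{anchor} $a$. Otherwise we have a \emph{right move} with anchor $b$. The \emph{gain} of a move is the best score of its side child if that child has size at most $s$, and zero otherwise. Which moves exist does not depend on the letters of $w$.

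A \emph{run} is a sequence of moves, and its gain is the sum of their gains. It is an \emph{$(X,Y)$-run} if all its left anchors lie in $X$ and all its right anchors lie in $Y$.

\begin{lem}\label{lem:runs}
For all constants $\delta>0$ and $r$ there is a $c>0$ such that the following holds if $S\le n\le M^r$. There is a random set $U\subseteq\Z$ of period $S$ and density $\O(M^{-c})$, independent of $w$ and its placement. With probability at least $1-1/n$, the letters of $w$ in $U$ yield estimates of the best gain of an $(X,Y)$-run between two configurations, for all regions $X,Y$ and all pairs joined by such a run. Every estimate is at most the true value and at least the true value minus $\delta S$.
\end{lem}

\begin{proof}
There are $M^{\O(1)}$ configurations. We apply Theorem~\ref{thm:weighted}, with error $\delta/6$, to programs of length $M$ whose states are configurations. We amplify it by a factor $\O(\log n)$, so that all applications are correct with probability $1-1/n$.

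\emph{Two blocks.} Let $X'$ and $Y'$ be blocks, and suppose that the gains of left moves are known. An $(X',Y')$-run splits into $M$ possibly empty parts, where the right anchors of part $i$ lie in the $i$-th cell of $Y'$ from the right. Let column $i$ contain the pairs of configurations joined by such a part, and weight each pair by its best gain. Take as offset the best gain when right moves count zero. The difference lies in $[0,2s]$ and is determined by the cell and its left neighbour. After scaling by $2s$, Theorem~\ref{thm:weighted} estimates the best gain from below within $\delta sM/3$. We use the same pattern of queried cells in every block.

\emph{A block and a region.} For $(X',Y)$-runs, maximize the sum of these estimates over all ways to concatenate nonempty $(X',Y')$-runs with $Y'\subseteq Y$. Let $W$ be the result for the true left gains, and $W_0$ the result when left gains are set to zero. Both are lower bounds on the best gain. We can compute $W_0$ from the sampled cells. To compute $W$, we also read $X'$ and the following cell.

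\emph{Two regions.} Form a program whose column $i$ contains the pairs joined by an $(X',Y)$-run, where $X'$ is the $i$-th block of $X$. Use the offset $W_0$ and the hidden weight $W-W_0$ clipped to $[0,2sM]$. The total weight of an edge is at most $\max\{W,W_0\}$, and hence at most its best gain.

An optimal $(X,Y)$-run splits into at most $2M$ runs between pairs of blocks, because its anchors move monotonically. Its left moves anchored in one block gain at most $2sM$. So, on each of its edges, both $W$ and $W_0+2sM$ are at least its gain minus the errors of the pieces involved. Thus some path has total weight at least the optimal gain minus $2\delta S/3$. Apply Theorem~\ref{thm:weighted} again, scaled by $2sM$, with independent randomness and with the same pattern of queried blocks in every region. This loses at most $\delta S/3$ more.

Let $U$ consist of the queried cells and blocks, together with their neighbouring cells. Decreasing $c$ absorbs the factor $\O(\log n)$.
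\end{proof}

\subsection{The testers}

\begin{proof}[Proof of Theorem~\ref{thm:cfl}]
Take $H$ and $K$ from Lemma~\ref{lem:forks} with parameter $\eps/2$, and let $M=\lfloor n^{1/(2H)}\rfloor$. For each $i<H$, apply Lemma~\ref{lem:runs} with $s=s_i$, $S=s_{i+1}$ and a small constant $\delta$. This takes $\O(nM^{-c})=n^{1-\Omega(1)}$ nonadaptive queries.

Consider all ways of assembling a partial tree for $w$ from blanks, single rules, and nonempty runs between pairs of regions. Let $R$ be the largest sum of estimated gains, and output $n-R$. If all estimates are correct, then $R\le\agr(w)$.

For the converse, take the tree and the index $i$ from Lemma~\ref{lem:forks}. Its $s$-large nodes form a tree with at most $Kn/S$ forks, and hence with $\O(n/S)$ leaves. Each of these leaves scores at most $2s$. Making them blank costs $\O(n/M^2)$. The other $s$-large nodes, apart from the forks, form $\O(n/S)$ runs.

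Cut a run whenever an end of its interval enters another region. The side child of such a move contains the first or last position of a region. Side children are pairwise disjoint, so there are $\O(n/S)$ cuts. We obtain $\O(n/S)$ runs between pairs of regions, with a constant independent of $\delta$. Therefore $R\ge\agr(w)-\eps n/2-\O(\delta n)-o(n)$. For small $\delta$ and large $n$, this is at least $\agr(w)-\eps n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sw}]
Let $L$ be context-free. The set $U$ of all positions queried above has period $s_H\le n$, and the estimator works for every placement of the word. Identify positions with time instants, and choose $U$ once. Store one period of $U$, the time modulo the period, and those letters of the window that arrived at times in $U$. This takes $n^{1-\Omega(1)}$ bits. At each step run the estimator, drawing its random choices conditionally on $U$.

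Now let $L$ have branching programs of polynomial width. The window lies in an interval $(in,(i+2)n]$. Pad its program to this interval with columns of weight zero. The query set $Q$ of Theorem~\ref{thm:weighted}, for length $2n$ and error $\eps/2$, does not depend on the padding. So we can proceed as before with $U=Q+n\Z$.
\end{proof}

\section{Lower bounds}\label{sec:lb}

\begin{proof}[Proof of Proposition~\ref{prop:lb}]
This is the usual argument for equality. Take a set $\mathcal C\subseteq\{a,b\}^{n/2}$ of $2^{\Omega(n)}$ words with pairwise distance greater than $n/10$. For $u,v\in\mathcal C$, the word $uv^{\mathrm{rev}}$ is a palindrome if $u=v$. Otherwise its distance from every palindrome exceeds $n/10$. So a deterministic tester reaches distinct memory states on the words of $\mathcal C$.

For a randomized tester with $N$ memory states, the distributions of the state after distinct words of $\mathcal C$ have total variation distance at least $1/3$. They remain distinct when their entries are rounded down to multiples of $1/(4N)$. Hence $(4N+1)^N\ge|\mathcal C|$, and $\log N=\Omega(\log n)$.
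\end{proof}

\section{Further research}

We have shown that every context-free language can be tested with a polynomial saving, in queries and in space. Several questions remain.
\begin{itemize}
\item Can the exponent in Theorems~\ref{thm:cfl} and~\ref{thm:sw} be made independent of the language and of $\eps$? Our proof needs both to be fixed.
\item Do $n^{o(1)}$ queries suffice for branching programs of polynomial width?
\item How far beyond $\O(\log n)$ can the space of a one-pass algorithm grow while still implying a sublinear tester?
\end{itemize}

\end{document}
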